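\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
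\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\s}{\mathfrak{s}}

\title{On the $\ell$-independence of each cohomology group of Rapoport--Zink spaces of EL type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Each compactly supported $\ell$-adic cohomology group of a Rapoport--Zink tower of EL type is shown to be independent of $\ell$, together with the actions of the two $p$-adic groups and of the Weil--Deligne group. There is no condition on the degree, the level, the ramification or the isocrystal. The reason is motivic: on each Bernstein block, the motive of a space of local shtukas for $\GL_n$ is the product of an invertible motive and a mixed Tate motive. We obtain this from an analogue of Green's formula for vector bundles on the Fargues--Fontaine curve.
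\end{abstract}

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$ and Weil group $W_K$, and $C$ the completion of an algebraic closure of $K$. Let $\ell\neq p$ be a prime. For a quasi-compact separated rigid space $\X$ over $K$, Mieda showed that the eigenvalues of $W_K$ on $H^i_c(\X_C,\Q_\ell)$ are Weil numbers (\cite{M1}), and that the alternating sum of the traces is independent of $\ell$ (\cite{M2}; see also \cite{Wu}). One expects that each cohomology group is independent of $\ell$, monodromy included. We prove this for a large class of the rigid spaces through which the Weil group enters the local Langlands correspondence.

Let $(G,b,\mu)$ be a local Shimura datum over $K$ with reflex field $K_\mu$, and $(\M_U)_U$ the associated tower of smooth rigid spaces, indexed by the compact open subgroups $U$ of $G(K)$ (\cite{RV}, \cite{SW}). Write $J_b$ for the automorphism group of the $G$-isocrystal $b$. The group $G(K)\times J_b\times W_{K_\mu}$ acts on
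\[
 H^i_\ell=\varinjlim_U H^i_c(\M_{U,C},\Ql).
\]
A \textsl{Weil--Deligne structure} on a vector space is a smooth action $r$ of the Weil group together with a locally nilpotent operator $N$ satisfying the usual commutation rule. Over $\Ql$ it gives the action $\Phi^m\gamma\longmapsto r(\Phi^m\gamma)\exp(t_\ell(\gamma)N)$, where $\Phi$ is a Frobenius lift, $\gamma$ lies in the inertia group, and $t_\ell$ is the tame character.

\medskip
\noindent\textbf{Theorem A} (Theorem \ref{MainA})\textbf{.}
\textit{Assume that $G$ is a product of Weil restrictions of inner forms of general linear groups. For every $i$ there is a smooth representation $H^i$ of $G(K)\times J_b$ over $\overline{\Q}$, with a commuting Weil--Deligne structure, such that for every $\ell\neq p$ and every embedding $\iota\colon\overline{\Q}\longrightarrow\Ql$ we have
\[
 H^i_\ell\cong H^i\otimes_{\overline{\Q},\iota}\Ql
\]
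as representations of $G(K)\times J_b\times W_{K_\mu}$.}

\medskip
This covers all Rapoport--Zink towers of EL type. Nothing is semisimplified. Hence the individual groups $\Ext^j_{J_b}(H^i_c(\M_{U,C},\Ql),\rho)$, for $\rho$ irreducible and defined over $\overline{\Q}$, are independent of $\ell$, and so are the Jordan forms of Frobenius and of monodromy on them.

Theorem A comes from a statement about motives. Let $\Bun_n$ be the stack of vector bundles of rank $n$ on the Fargues--Fontaine curve, $i_b$ the inclusion of the stratum attached to an isocrystal $b$, and $T_V$ the motivic Hecke operator attached to an algebraic representation $V$ of $\GL_n$ (\cite{FS}, \cite{S3}). The motives of the spaces of local shtukas with one leg are of the form $i_{b'}^*T_Vi_{b!}\pi$ with $\pi$ compactly induced.

\medskip
\noindent\textbf{Theorem B} (Theorem \ref{MainB})\textbf{.}
\textit{To every $b$ and every Bernstein block $\s$ of $J_b$ one can attach an invertible motive $\chi_{b,\s}$ over $\overline{\F}_q$ with the following property. For every $V$, every $\pi$ in $\s$ and every $(b',\s')$, the $\s'$-component of $i_{b'}^*T_Vi_{b!}\pi$ is the tensor product of $\chi_{b',\s'}\otimes\chi_{b,\s}^{-1}$ and a mixed Tate motive.}

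\medskip
For the Lubin--Tate and Drinfeld towers, the individual cohomology groups were determined by Boyer and Dat (\cite{Boy}, \cite{Da}). For unramified data of EL type, Shin gave a procedure for computing the alternating sum (\cite{Sh}). The closest earlier result is that of Scholze (\cite{S3}), who built the motivic formalism used here and deduced that the semisimple parameters of \cite{FS} are independent of $\ell$ for every $G$. That is a statement on traces, and it does not separate cohomological degrees. The existence of a motive does not separate them either, since the Betti numbers of a mixed motive over $\overline{\F}_q$ are not known to be independent of $\ell$. The work of Hansen and Mann on the categorical Langlands conjecture for $\GL_n$ (\cite{HaM}) compares sheaves on $\Bun_n$ with coherent sheaves, one $\ell$ at a time. To reach Theorem A in that way, one would also have to show that the coherent sheaves matching the $i_{b!}\pi$ do not depend on $\ell$. We do not use that work.

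The proof runs as follows. We start with the Hecke translates of the supercuspidal representations of $\GL_n(K)$ and close up under Eisenstein functors. This gives a category $\cT_n$ of motivic sheaves on $\Bun_n$. We do not compute their stalks. Instead we prove that $R\Gamma_c(\Bun_n,\cF\otimes\cF')$ is a Tate motive for all $\cF,\cF'\in\cT_n$. This forces the stalks to be Tate up to an invertible factor, and the degree of an invertible motive is independent of $\ell$. The lemmas on invertible motives are in \S\ref{sec-motives}, the geometry is in \S\ref{sec-hecke} and \S\ref{sec-constant}, supercuspidal representations are treated in \S\ref{sec-sc}, and \S\ref{sec-general} contains the induction on $n$.

Several ideas are borrowed. The computation in \S\ref{sec-constant} is modelled on Green's formula (\cite{Gr}) and its version for curves (\cite{Ka}), and the stacks which appear there are variants of the zastava spaces of \cite{FM}. Eisenstein functors and their relation to Hecke operators go back to \cite{BG}. On the Fargues--Fontaine curve they are studied in \cite{HHS}, which also relates them to the functors $i_{b!}$. The use of the spectral action at irreducible parameters follows \cite{AL}. Studying a product of two spaces instead of one space recalls Lusztig's treatment of Frobenius eigenvalues on Deligne--Lusztig varieties (\cite{Lu}).

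\bigskip
\noindent\textbf{Notation and Conventions}\ \,
Put $k=\overline{\F}_q$ and $\Lambda=\overline{\Q}$, and fix $\sqrt q\in\Lambda$. Stacks are small v-stacks over $*=\Spd k$. A bundle is a vector bundle on the relative Fargues--Fontaine curve, and a subbundle has locally free quotient. Rigid spaces are written in sans serif. Representations of $p$-adic groups are smooth and over $\Lambda$, and $\ind$ is compact induction. A subcategory is \textsl{localizing} if it is full, stable and closed under direct sums; it is then closed under direct summands. Given localizing subcategories of sheaves on several stacks, $\mathcal{A}_1\boxtimes\cdots\boxtimes\mathcal{A}_h$ is the localizing subcategory on the product generated by the external products.

\section{Motives}\label{sec-motives}
\subsection{}
We first state, in \ref{six}--\ref{satake}, the results of Scholze which we use. Then we prove three lemmas, the last two of which concern invertible motives.

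\subsection{}\label{six}
For a stack $Y$, let $D(Y)$ be the category of overconvergent motivic sheaves of $\Lambda$-modules (\cite{S2}, \cite[\S2]{S3}). It satisfies v-descent and has functors $\otimes$, $f^*$, $f_!$ with base change, the projection formula, and excision for closed generalizing subsets. The functor $f_!$ exists for $\Bun_n\longrightarrow *$ and for partially proper morphisms which are representable in locally spatial diamonds and locally of finite dimension. It therefore exists for every morphism between the stacks considered below. The category $D(*)$ is Voevodsky's category $\DM$ of motives over $k$, and the pullback $\DM\longrightarrow D(\Spd C)$ has a symmetric monoidal left inverse, the nearby cycle functor.

Let $\DT\subset\DM$ be the localizing subcategory generated by the $\Lambda(m)$, $m\in\Z$. We call its objects \textsl{Tate}. Since the higher $K$-groups of $k$ are torsion, $\Hom(\Lambda,\Lambda(m)[i])=0$ unless $m=i=0$. Thus a Tate motive is a direct sum of objects $\Lambda(m)[i]$.

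\subsection{}\label{strata}
The stack $\Bun_n$ is a union of open substacks each of which consists of finitely many strata $i_b\colon\Bun_n^b\longrightarrow\Bun_n$. The category $D(\Bun_n)$ is compactly generated, and pullback along $\Bun_n^b\longrightarrow */J_b$ gives
\[
 D(\Bun_n^b)\cong D(J_b)\otimes\DM,
\]
where $D(J_b)$ is the derived category of representations (\cite[\S3]{S3}). The same holds for products of the stacks $\Bun_n$. If $b$ is basic, then $\Bun_n^b=*/J_b$ is open and $J_b$ is an inner form of $\GL_n(K)$. We write $j$ for the inclusion of the stratum of the trivial bundle. For a unimodular $p$-adic Lie group $H$, the functor $R\Gamma_c(*/H,-)$ is that of derived coinvariants (\cite[\S5]{HeM}). For $Y$ a product of stacks $\Bun_n$ we put
\[
 \langle\cF,\cF'\rangle=R\Gamma_c(Y,\cF\otimes\cF')\in\DM.
\]

\subsection{}\label{div}
The space $\Div^1$ of divisors of degree one is proper over $*$. By \cite[\S4]{S3}, an object of $D(\Div^1)$ is a motive $M\in\DM$ with a Weil--Deligne structure, where now $N\colon M\longrightarrow M(-1)$. Those with $M\in\DT$ are the \textsl{mixed Tate} motives, and this condition can be tested after pullback to $\Spd C$. They form a localizing tensor subcategory $\cL$. The functor $R\Gamma_c(\Div^1,-)$ is the cohomology of the Weil--Deligne group, so it sends $\cL$ to $\DT$.

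If $Y$ is a product of stacks $\Bun_n$, then $D(Y)\otimes_{\DT}\cL\longrightarrow D(Y\times\Div^1)$ is fully faithful with image $D(Y)\boxtimes\cL$ (\cite[\S6]{S3}). Forgetting the Weil--Deligne structure gives a functor
\[
 \mathrm{F}\colon D(Y)\boxtimes\cL\longrightarrow D(Y).
\]
It commutes with the functors defined by correspondences between such stacks $Y$.

\subsection{}\label{satake}
For a partition $\lambda$ with at most $n$ parts, let $\Hk_\lambda$ classify a point $x\in\Div^1$ and an inclusion $E\subset E'$ of bundles of rank $n$ such that $E'/E$ is \textsl{of type $\lambda$ at $x$}, that is, v-locally isomorphic to $\bigoplus_i\cO/I_x^{\lambda_i}$. Pulling back through $E$ and applying $!$-pushforward to $(E',x)$ defines
$T^+_\lambda\colon D(\Bun_n)\longrightarrow D(\Bun_n\times\Div^1)$.
Exchanging $E$ and $E'$ defines $T^-_\lambda$. We also regard these functors as endofunctors of $D(\Bun_n\times\Div^1)$, and we abbreviate $T^\pm_{(1^r)}$ to $T^\pm_r$.

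By \cite[\S\S5--6]{S3}, for each finite set $I$ there is a monoidal functor $V\longmapsto T_V$ from representations of $\GL_n^I$ to $\cL^{\otimes I}$-linear endofunctors of $D(\Bun_n)\otimes_{\DT}\cL^{\otimes I}$, functorial in $I$. For $V=\bigwedge^r\std$ and its dual, we get $T^+_r$ and $T^-_r$ up to an invertible object of $\cL$ with trivial action of inertia. The resulting excursion operators act on representations of $\GL_n(K)$ as those of \cite{FS} do.

We put $t_V=\mathrm{F}T_V$ and $t^\pm=\mathrm{F}T^\pm_1$. Monoidality shows that $t_V$ preserves compact objects, and that $\cF$ is a direct summand of $t^\pm t^\mp\cF$ up to twist and shift. Pushing forward from $\Hk_{(1)}$ to $\Div^1$ and applying $\mathrm{F}$, we obtain
\begin{equation}\label{adj}
 \langle t^+\cF,\cF'\rangle\cong\langle\cF,t^-\cF'\rangle.
\end{equation}

\subsection{}\label{real}
The theory is defined with coefficients in $\Z[1/p]$. Modulo $\ell^m$ it becomes the theory of overconvergent \'etale sheaves, compatibly with $\otimes$, $f^*$ and $f_!$ (\cite[\S2]{S3}). For a motive $M$ over $\Spd C$ put $\widehat M=R\varprojlim_m M/\ell^m$. Motives over $\Spd C$ are compactly generated. Let $\omega$ be the colimit-preserving functor which agrees with $M\longmapsto\widehat M$ on compact objects. Given $\iota\colon\Lambda\longrightarrow\Ql$, extension of scalars yields a symmetric monoidal functor $\omega_\iota$ from $D(\Spd C)$ to complexes over $\Ql$. On $\DM$ it is the usual $\ell$-adic realization.

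The realization of an object of $D(\Div^1)$ carries an action of $W_K$, which is trivial if the object comes from $\DM$. For an object of $\cL$, it is obtained by forgetting the Tate twists, extending scalars, and applying the formula of \S1 for a suitable choice of $\Phi$ and $t_\ell$ (\cite[\S4]{S3}).

\subsection{Lemma}\label{comparison}
\textit{Let $f\colon\X\longrightarrow\operatorname{Spa}C$ be a smooth partially proper rigid space. There is a canonical isomorphism $H^i(\omega_\iota f_!\Lambda)\cong H^i_c(\X,\Ql)$.}

\begin{proof}
Work over $\Z[1/p]$. Let $\V$ run through the partially proper open subsets of $\X$ with quasi-compact closure, and let $M_\V$ be the $!$-pushforward of the unit from $\V$. Then $f_!\Z[1/p]=\varinjlim M_\V$. By smoothness, $\Hom(M_\V,-)$ is the cohomology of $\V$ up to twist and shift. If $\overline{\V}\subset\V'$, restriction from $\V'$ to $\V$ factors through the cohomology of $\overline{\V}$, which commutes with filtered colimits. Hence $M_\V\longrightarrow M_{\V'}$ factors through a compact object. It follows that
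\[
 \omega f_!\Z[1/p]=\varinjlim_\V\widehat{M}_\V=\varinjlim_\V R\varprojlim_m R\Gamma_c(\V,\Z/\ell^m).
\]
The subsets $\V$ and the quasi-compact open subsets are mutually cofinal. So the right hand side computes $H^i_c(\X,\Z_\ell)$ by \cite[Proposition 2.1 (iv)]{Hu}. The construction is compatible with finite \'etale pullback and with semilinear automorphisms.
\end{proof}

\subsection{Lemma}\label{summand}
\textit{Let $M,M'\in\DM$. If $M\otimes M'$ is non-zero and Tate, then $M$ has an invertible direct summand.}

\begin{proof}
After twisting and shifting $M'$, there are maps $e\colon\Lambda\longrightarrow M\otimes M'$ and $f\colon M\otimes M'\longrightarrow\Lambda$ with $fe=1$. For $x\in R=\Hom(\Lambda,M\otimes M')$, let $u_x$ be the composite
$M\longrightarrow M\otimes M'\otimes M\longrightarrow M$
of $x\otimes1$ and the contraction of the last two factors by $f$. Put $x_1=e$ and $x_{m+1}=(u_e\otimes1)x_m$. Then $u_{x_m}=u_e^m$.

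Fix a realization $\omega_\iota$. The class of $e$ lies in $H\otimes H'$ for some finite-dimensional graded subspaces $H\subset H^*(\omega_\iota M)$ and $H'\subset H^*(\omega_\iota M')$. The realization of $u_e$ has image in $H$ and supertrace $\pm1$. So it is not nilpotent, and the classes of all $x_m$ lie in $H\otimes H'$. Since $M\otimes M'$ is Tate, $R\otimes_\Lambda\Ql$ injects into $H^0(\omega_\iota(M\otimes M'))$. Therefore the $x_m$ are linearly dependent over $\Lambda$, and $u_e$ is algebraic over $\Lambda$. Consequently some polynomial in $u_e$ without constant term is an idempotent with non-zero realization. It has the form $u_x$. Let $M_0$ be its image.

The maps $\Lambda\longrightarrow M_0\otimes M'$ and $M'\otimes M_0\longrightarrow\Lambda$ induced by $x$ and $f$ satisfy the triangle identity on $M_0$. The other triangle composite is then an idempotent of $M'$, whose image is a dual of $M_0$. Thus $M_0\otimes M_0^\vee$ is a direct summand of $M\otimes M'$, and is Tate. For the algebra $A=\bigoplus_{m,i}\Hom(M_0,M_0(m)[i])$ this gives $A\otimes_\Lambda\Ql\cong\End(H^*(\omega_\iota M_0))$. Hence $A$ is a matrix algebra over $\Lambda$. Its bigrading is an action of a torus by inner automorphisms, and so fixes an idempotent of rank one. Let $\chi$ be the image of this idempotent. Then $\chi\otimes\chi^\vee$ is Tate with one-dimensional realization, and the evaluation map $\chi\otimes\chi^\vee\longrightarrow\Lambda$ is non-zero. It is therefore an isomorphism.
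\end{proof}

\subsection{Lemma}\label{degree}
\textit{Let $\chi\in\DM$ be invertible. The degree $d(\chi)$ in which the line $H^*(\omega_\iota\chi)$ is placed is independent of $\ell$ and $\iota$.}

\begin{proof}
The motive $\chi$ is compact. Let $P^\bullet$ be its weight complex, a bounded complex of Chow motives (\cite{Bon}). The weight complex functor is monoidal (\cite{Ao}), and numerical motives form a semisimple abelian category (\cite{Ja}) in which a product of non-zero objects is non-zero. Hence, modulo numerical equivalence, $P^\bullet$ has cohomology in a single degree $w$.

For $a\neq w$ we can therefore find correspondences $h$ such that $dh+hd=1+\nu$ on $P^a$, with $\nu$ numerically trivial. By \cite{KM}, the K\"unneth projectors are algebraic cycles which do not depend on $\ell$. So all positive powers of $\nu$ have trace zero on each $H^c(\omega_\iota P^a)$, and $dh+hd$ is invertible there. It maps $\ker d$ into $\operatorname{im}d$. Thus $H^c(\omega_\iota P^\bullet)$ is exact outside degree $w$. The weight spectral sequence $H^c(\omega_\iota P^a)\Longrightarrow H^{a+c}(\omega_\iota\chi)$ now gives
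\[
 \dim H^{w+c}(\omega_\iota\chi)=\sum_a(-1)^{a-w}\dim H^c(\omega_\iota P^a).
\]
Again by \cite{KM}, each dimension on the right is up to sign an intersection number independent of $\ell$ and $\iota$.
\end{proof}

\section{Hecke correspondences}\label{sec-hecke}
\subsection{}
In this section we collect the fibrations which can be integrated out without leaving Tate motives. We then apply them to Hecke operators.

\subsection{}
Call a commutative group stack $g\colon\cG\longrightarrow Y$ \textsl{acyclic} if $g^*$ is fully faithful after every base change, and $c(\cG)=g_!\Lambda$ is invertible and of the form $\Lambda(m)[i]$ at each geometric point. The affine line over an untilt is acyclic, and so is the classifying stack $*/K$ of the additive group $K$. For a family of bundles $E$, let $\cB(E)$ be the group stack of extensions of $\cO$ by $E$.

\subsection{Lemma}\label{acyclic}
\textit{
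\begin{itemize}
 \item[\textup{(i)}] If $f\colon P\longrightarrow Y$ is a torsor under an acyclic $\cG$, then $f^*$ is fully faithful and $f_!\Lambda\cong c(\cG)$.
 \item[\textup{(ii)}] The group stack $\cB(E)$ is acyclic.
 \item[\textup{(iii)}] If $\cG$ is acyclic over a product of strata, then $c(\cG)\cong\theta(m)[i]$ for a character $\theta$ of the product of the groups $J_b$.
\end{itemize}}

\begin{proof}
(i) Full faithfulness follows by v-descent. Since $P\times_YP\cong\cG\times_YP$, we have $f^*f_!\Lambda\cong f^*c(\cG)$, and hence $f_!\Lambda\cong c(\cG)$.

(ii) Let $\cG\longrightarrow\cG''$ be a surjective homomorphism with acyclic fiber $\cG'$. By (i), $c(\cG)\cong c(\cG')\otimes c(\cG'')$, and $\cG$ is acyclic if and only if $\cG''$ is. We may work v-locally on the base, or over a geometric point, and choose an untilt. We have $\cB(\cO)=*/K$, and there are surjections $\cB(\cO(-m-1))\longrightarrow\cB(\cO(-m))$ with fiber the affine line. So $\cB(\cO(-m))$ is acyclic for $m\ge0$. For large $m$ there is an exact sequence $0\to\cO(-m-1)^a\to\cO(-m)^{a'}\to E\to0$ (\cite[Proposition II.3.1]{FS}). As the curve has no $H^2$, it gives a surjection $\cB(\cO(-m))^{a'}\longrightarrow\cB(E)$ with fiber $\cB(\cO(-m-1))^a$.

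(iii) The underlying object of $\DM$ becomes $\Lambda(m)[i]$ over $\Spd C$, so it is $\Lambda(m)[i]$ by \ref{six}. Its endomorphism algebra is $\Lambda$, so the group acts by a character.
\end{proof}

\subsection{}
A morphism $f$ of stacks over $(\Div^1)^h$ is called \textsl{elementary} if $f_!\Lambda$ lies in the localizing subcategory generated by the pullbacks of $\cL^{\boxtimes h}$. This class is stable under base change and composition. Let $x$ be one of the $h$ given points of $\Div^1$. A module of type $(1^r)$ at $x$ will be called a \textsl{vector space at $x$}; it is a vector bundle on the untilt.

\subsection{Lemma}\label{elementary}
\textit{Let $T$, $T'$ be modules of type $\lambda$ at $x$, and $V$ a vector space at $x$. Torsors under $T$, Grassmannians of $V$, and the sheaf $\Isom(T,T')$ are elementary over the base.}

\begin{proof}
For $V$ of rank $r$, the Thom isomorphism gives $c(V)\cong c(\cO/I_x)^{\otimes r}$, and $c(\cO/I_x)$ is an invertible object of $\cL$ with trivial action of inertia. The $I_x$-adic filtration of $T$ and Lemma \ref{acyclic} (i) give the first assertion. The second follows from the projective bundle formula.

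Next take two vector spaces $V$, $V'$ of the same rank. By the projective bundle formula we may assume that $V$ has a complete flag $(V_i)$. The extensions of an injection $V_{i-1}\longrightarrow V'$ to an injection of $V_i$ form the complement of a subtorsor in a torsor under $\Hom(V_i/V_{i-1},V')$. By excision, $\Isom(V,V')$ is elementary.

In general, let $\operatorname{soc}T$ be the kernel of $I_x$ and put $V_i(T)=(\operatorname{soc}T\cap I_x^{i-1}T)/(\operatorname{soc}T\cap I_x^iT)$. The map $\Hom(T,T')\longrightarrow\bigoplus_i\Hom(V_i(T),V_i(T'))$ is surjective, its kernel has constant type, and $\Isom(T,T')$ is the inverse image of $\prod_i\Isom(V_i(T),V_i(T'))$. These statements are v-local, and clear for $T=T'=\bigoplus\cO/I_x^{\lambda_i}$. The last assertion follows.
\end{proof}

\subsection{Lemma}\label{pieri}
\textit{Let $\mathcal{A}\subset D(\Bun_n\times\Div^1)$ be a localizing subcategory stable under tensor product with $\cL$ and under all $T^\pm_r$. Then it is stable under all $T^\pm_\lambda$.}

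\begin{proof}
We use induction on $|\lambda|$, and then on the dominance order. Let $r$ be the number of parts of $\lambda$ and $\nu=\lambda-(1^r)$. Consider the correspondence of chains $E\subset E''\subset E'$ with $E''/E$ of type $(1^r)$ and $E'/E''$ of type $\nu$, both at $x$. It is a composite, so it preserves $\mathcal{A}$ in both directions. Stratify it by the type $\kappa$ of $T=E'/E$. The stratum classifies, over $\Hk_\kappa$, subspaces $W\subset\operatorname{soc}T$ of rank $r$ with $T/W$ of type $\nu$. This condition prescribes the ranks of the spaces $W\cap I_x^iT$. So the stratum is an iterated torsor under vector spaces over a product of Grassmannians, and it is elementary over $\Hk_\kappa$.

If the stratum is non-empty, then $\kappa$ is obtained from $\nu$ by adding $r$ boxes in distinct rows, whence $\kappa\le\lambda$. For $\kappa=\lambda$ we must have $W=\operatorname{soc}T$, and the stratum is $\Hk_\lambda$ itself. We conclude by excision.
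\end{proof}

\subsection{}
For $n=n_1+n_2$, let $\Bun_{n_1,n_2}$ classify exact sequences $0\to A\to E\to B\to0$ of bundles with $A$ of rank $n_1$ and $B$ of rank $n_2$. Let $\alpha$ and $\beta$ be its projections to $\Bun_n$ and to $\Bun_{n_1}\times\Bun_{n_2}$. Thus $\beta$ is the group stack $\cB(B^\vee\otimes A)$. Put
\[
 \Eis_{n_1,n_2}=\alpha_!\beta^*,\qquad\CT_{n_1,n_2}=\beta_!\alpha^*.
\]
The projection formula gives $\langle\Eis\cF,\cF'\rangle\cong\langle\cF,\CT\cF'\rangle$.

\subsection{Lemma}\label{commute}
\textit{The functors $T^\pm_r\circ\Eis$ and $\CT\circ\,T^\pm_r$ have finite filtrations whose graded pieces are, respectively,
\[
 \Eis\circ\,(T^\pm_s\boxtimes T^\pm_{r-s})\quad\text{and}\quad(T^\pm_s\boxtimes T^\pm_{r-s})\circ\CT,
\]
up to invertible objects of $\cL$ with trivial action of inertia. Here both Hecke operators are taken at the same point.}

\begin{proof}
Let $Y_s$ classify $(x,E\subset E')\in\Hk_{(1^r)}$ with subbundles $A\subset E$ and $A'\subset E'$ of rank $n_1$ such that $A\subset A'$ has type $(1^s)$ and $B=E/A\subset B'=E'/A'$ has type $(1^{r-s})$. The $Y_s$ are the strata of each of the two fiber products of $\Hk_{(1^r)}$ and $\Bun_{n_1,n_2}$ over $\Bun_n$. Fix $A\subset A'$, $B\subset B'$ and the extension $E$. Then $E'/E$ is a subspace of $E(x)/E$ with prescribed intersection with $A(x)/A$ and prescribed image in $B(x)/B$. Such subspaces form a torsor under a vector space at $x$. The same is true if we fix $E'$ and vary $E$. Now use excision and Lemma \ref{acyclic} (i).
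\end{proof}

\section{Constant terms of Eisenstein series}\label{sec-constant}
\subsection{}
We now express the constant term of an Eisenstein series by operations on bundles of smaller rank. Fix $n=n_1+n_2=n'_1+n'_2$ with all four summands positive. Let $Y$ classify a bundle $E$ of rank $n$ with two subbundles $A$, $A'$ of ranks $n_1$, $n'_1$. Put $B=E/A$ and $B'=E/A'$, and let $u\colon A\longrightarrow B'$ be the natural map. The functor $\CT_{n'_1,n'_2}\circ\Eis_{n_1,n_2}$ is given by the correspondence $Y$ from $(A,B)$ to $(A',B')$. At a geometric point of $Y$, let $r$ be the generic rank of $u$ and $d$ the length of the torsion of its cokernel.

\subsection{Lemma}\label{plucker}
\textit{The locus $r\le r_0$ is closed in $Y$, and the locus $d\ge d_0$ is closed in the locus $r=r_0$. Over the stratum $Y_{r,d}$ where both are constant, there are subbundles $C_1\subset A$ and $C'_2\subset B'$ such that $u$ factors through an inclusion $A/C_1\subset C'_2$ of bundles of rank $r$, whose determinant defines a relative divisor of degree $d$.}

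\begin{proof}
The locus where a section of a bundle vanishes identically is closed and generalizing, because spaces of sections are separated. Applying this to $\bigwedge^{r_0+1}u$ gives the first assertion. Now work over a base $S$ on which $r$ is constant. If $r=0$ there is nothing to prove. Otherwise the section $\bigwedge^ru$ is non-zero on each geometric fiber, and its divisor of zeros has degree $d$. The divisors of degree $d_0$ on which it vanishes form a closed subspace of $\Div^{d_0}\times S$. As $\Div^{d_0}$ is proper, its image $\{d\ge d_0\}$ is closed.

Over the locus $d=d_0$, this subspace is proper and bijective on geometric points. Hence it maps isomorphically to the base (\cite[Lemma 12.5]{S1}). We obtain a relative divisor, and dividing $\bigwedge^ru$ by it gives a nowhere vanishing section. This section satisfies the Pl\"ucker and Segre equations, as can be checked on geometric fibers. It thus defines a quotient bundle $A/C_1$ and a subbundle $C'_2\subset B'$, both of rank $r$. The factorization of $u$ is again checked on geometric fibers.
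\end{proof}

\subsection{}\label{green}
Over $Y_{r,d}$, let $\widetilde A\subset E$ be the inverse image of $C'_2$. It is the saturation of $A+A'$, while $C_1=A\cap A'$. Put
\[
 Z=\widetilde A/C_1,\quad C_2=A/C_1,\quad C_3=A'/C_1,\quad C'_3=\widetilde A/A,\quad C_4=E/\widetilde A.
\]
These are bundles, and $C'_2=\widetilde A/A'$. With $T=Z/(C_2\oplus C_3)$ we have
\begin{equation}\label{zastava}
 C_2\subset C'_2,\qquad C_3\subset C'_3,\qquad C'_2/C_2\cong T\cong C'_3/C_3,
\end{equation}
and $Z$ is recovered from these data as $C'_2\times_TC'_3$. We also have four extensions
\begin{equation}\label{four}
\begin{aligned}
 &0\to C_1\to A\to C_2\to0,&\qquad&0\to C'_3\to B\to C_4\to0,\\
 &0\to C_1\to A'\to C_3\to0,&&0\to C'_2\to B'\to C_4\to0.
\end{aligned}
\end{equation}
Let $W_{r,d}$ be the stack of the data \eqref{zastava} and \eqref{four}. The morphism $Y_{r,d}\longrightarrow W_{r,d}$ is a composite of three torsors:
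\begin{itemize}
 \item We choose an extension $\widetilde A$ of $Z$ by $C_1$ whose pullbacks to $C_2$ and $C_3$ are identified with $A$ and $A'$. This is a torsor under the torsion module $\mathcal{E}xt^1(T,C_1)$.
 \item We choose an extension $E/C_1$ of $C_4$ by $Z$ whose pushouts to $C'_3$ and $C'_2$ are identified with $B$ and $B'$. Since $(C'_2\oplus C'_3)/Z\cong T$, this is a torsor under $\mathcal{H}om(C_4,T)$.
 \item We lift the extension $E/C_1$ along $\widetilde A\longrightarrow Z$ to an extension $E$ of $C_4$ by $\widetilde A$. This is a torsor under $\cB(C_4^\vee\otimes C_1)$.
\end{itemize}
None of these choices is obstructed, because $H^1$ of a torsion module and $H^2$ of a bundle vanish.

\subsection{Proposition}\label{CTEis}
\textit{Put $\cT_0=\DT$. For $0<m<n$, let $\cT_m\subset D(\Bun_m)$ be localizing subcategories stable under Tate twists. Assume the following in all ranks $m<n$:
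\begin{itemize}
 \item $T^\pm_\lambda\cT_m\subset\cT_m\boxtimes\cL$ for every $\lambda$.
 \item $\Eis(\cT_{m_1}\boxtimes\cT_{m_2})\subset\cT_m$ and $\CT(\cT_m)\subset\cT_{m_1}\boxtimes\cT_{m_2}$ whenever $m=m_1+m_2$.
 \item $i_{b!}(\theta\otimes i_b^*\cF)\in\cT_m$ for every $\cF\in\cT_m$, every $b$ and every character $\theta$ of $J_b$.
\end{itemize}
Then $\CT_{n'_1,n'_2}\Eis_{n_1,n_2}(\cT_{n_1}\boxtimes\cT_{n_2})\subset\cT_{n'_1}\boxtimes\cT_{n'_2}$.}

\begin{proof}
By Lemma \ref{plucker}, excision and passage to a colimit, we may replace the correspondence $Y$ by $Y_{r,d}$. Stratify it further by the multiplicities of the divisor. Ordering the distinct points $x_1,\ldots,x_h$ of the divisor is a finite \'etale covering. We may pass to it, since the original functor becomes a direct summand. We now work over the complement $\Omega$ of the diagonals in $(\Div^1)^h$. Stratify once more, so that $T$ has a constant type $\lambda_i$ at each $x_i$.

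By Lemma \ref{elementary}, the first two torsors in \ref{green} are elementary, and so is the morphism which forgets the isomorphism $C'_2/C_2\cong C'_3/C_3$. By Lemma \ref{acyclic}, the third torsor contributes $c=c(\cB(C_4^\vee\otimes C_1))$. Hence the image of $\cF_1\boxtimes\cF_2$ lies in the localizing subcategory generated by the objects constructed as follows, for $L\in\cL^{\boxtimes h}$.
\begin{itemize}
 \item[(1)] Apply $\CT$ to $\cF_1$ and to $\cF_2$. This gives a sheaf on the stack of $(C_1,C_2,C'_3,C_4)$.
 \item[(2)] Take the tensor product with $c$.
 \item[(3)] Apply $T^+_{\lambda_i}$ at $x_i$ in the second variable and $T^-_{\lambda_i}$ at $x_i$ in the third, for $i=1,\ldots,h$. Take the tensor product with $L$ and apply $R\Gamma_c(\Omega,-)$. This gives a sheaf on the stack of $(C_1,C'_2,C_3,C_4)$.
 \item[(4)] Apply $\Eis$ to $(C_1,C_3)$ and to $(C'_2,C_4)$.
\end{itemize}
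All ranks involved are less than $n$. We check that each step preserves the external products of the categories $\cT_m$. For (1) and (4) this is the second assumption. For (2) it follows from the third assumption and Lemma \ref{acyclic} (iii), because a sheaf lies in the localizing subcategory generated by the extensions by zero of its restrictions to the strata. For (3), by the first assumption, it suffices to show that $R\Gamma_c(\Omega,L_1\boxtimes\cdots\boxtimes L_h)$ is Tate for $L_i\in\cL$. Excision along the partial diagonals reduces this to products of objects $R\Gamma_c(\Div^1,\bigotimes_{i\in I}L_i)$, which are Tate by \ref{div}.
\end{proof}

\section{Supercuspidal case}\label{sec-sc}
\subsection{}
In this section we treat the sheaves which start the induction. We call a representation \textsl{supercuspidal} if all its irreducible subquotients are. Let $\cS_n\subset D(\Bun_n)$ be the localizing subcategory generated by the objects $t_V(j_!\sigma)(m)$, with $\sigma$ a supercuspidal representation of $\GL_n(K)$. It is enough to take $\sigma$ finitely generated and projective, and $V$ a tensor product of copies of $\std$ and $\std^\vee$.

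\subsection{}\label{spectral}
Let $\cP_n$ be the stack over $\Lambda$ of $n$-dimensional smooth representations of $W_K$. It is the union of the open and closed substacks $\Hom(W_K/I',\GL_n)/\GL_n$, where $I'$ runs through the open subgroups of inertia which are normal in $W_K$. Forget $N$ in \ref{satake}. For a compact $\cF$, some $I'$ acts trivially on $t^\pm\cF$. The compact objects with this property for a fixed $I'$ form a subcategory stable under all $t_V$. Applying \cite[Theorem X.1.1]{FS} to the discrete groups $W_K/I'$, we obtain a $\Lambda$-linear action of the perfect complexes on $\cP_n$ on $D(\Bun_n)$. The vector bundle attached to $V$ acts by $t_V$, compatibly with the action of $W_K$, and functions act by excursion operators.

For an irreducible representation $\tau$ of the inertia group, the irreducible representations of $W_K$ containing $\tau$ have a common dimension $\delta(\tau)$. This gives a decomposition $\cL=\cL^{<n}\times\cL^{\ge n}$. It also shows that the locus $\cP_n^{\mathrm{irr}}$ of irreducible representations is open and closed. The parameters of \cite{FS} for $\GL_n$ are the usual ones (\cite[Theorem IX.7.4]{FS}). Hence $j_!\sigma$ is supported on $\cP_n^{\mathrm{irr}}$ for supercuspidal $\sigma$, and so are its translates $t_Vj_!\sigma$. Looking at the action of inertia on the tautological bundle, we get
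\begin{equation}\label{types}
 T^+_1\cS_n\subset D(\Bun_n)\boxtimes\cL^{\ge n},\qquad
 T^+_1D(\Bun_m)\subset D(\Bun_m)\boxtimes\cL^{<n}\quad(m<n).
\end{equation}

\subsection{}
Let $R$ be a commutative $\Lambda$-algebra and $\eta\colon K^\times\longrightarrow R^\times$ a character with open kernel. The line bundles $\cO(d)$ identify $\Bun_1$ with $\Z\times(*/K^\times)$. So $\eta$ defines an invertible $R$-module on $\Bun_1$. We write $\eta_n$ for its pullback along $\det\colon\Bun_n\longrightarrow\Bun_1$.

\subsection{Proposition}\label{sc}
\textit{
\begin{itemize}
 \item[\textup{(i)}] $T_V\cS_n\subset\cS_n\boxtimes\cL$.
 \item[\textup{(ii)}] $\cS_n\otimes\eta_n\subset\cS_n$.
 \item[\textup{(iii)}] $\CT_{n_1,n_2}\cS_n=0$ if $n_1,n_2>0$.
 \item[\textup{(iv)}] $\langle\cS_n,\cS_n\rangle\subset\DT$.
\end{itemize}}

\begin{proof}
(i) Let $L_0=\cO(\mathbb{G}_a)\otimes C_c^\infty(W_K)\in\cL$ be the regular representation of the Weil--Deligne group. The unit lies in the localizing subcategory generated by the twists of $L_0$: take the inertia invariants, the fiber of the derivation of $\cO(\mathbb{G}_a)$, and the cone of Frobenius minus one. For $\cF\in\cS_n$ we have $T_V\cF\otimes L_0\cong t_V\cF\boxtimes L_0$, which lies in $\cS_n\boxtimes\cL$.

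(ii) The representation $\sigma\otimes(\eta\circ\det)$ is supercuspidal if $\sigma$ is. On $\Hk_{(1)}$ we have $\det E'=(\det E)(x)$. So the two pullbacks of $\eta_n$ differ by an invertible $R$-module on $\Div^1$, given by a smooth character $W_K\longrightarrow R^\times$. The functor $\mathrm{F}$ trivializes it. Therefore $t^\pm(\cF)\otimes\eta_n\cong t^\pm(\cF\otimes\eta_n)$.

(iii) Let $\cF\in\cS_n$ and $Y=\Bun_{n_1}\times\Bun_{n_2}$. By \eqref{types}, $\CT T_1^+\cF$ lies in $D(Y)\boxtimes\cL^{\ge n}$. The category $D(Y)$ is generated by external products, by \ref{strata}. Hence Lemma \ref{commute} and \eqref{types} show that $\CT T_1^+\cF$ also lies in $D(Y)\boxtimes\cL^{<n}$. It is thus zero, and $\CT t^+\cF=0$. Now replace $\cF$ by $t^-\cF$ and use that $\cF$ is a direct summand of $t^+t^-\cF$ up to twist and shift.

(iv) By \eqref{adj} it suffices to consider $\langle j_!\sigma,t_Vj_!\sigma'\rangle$, with $\sigma'$ finitely generated and projective and $V=\std^{\otimes a}\otimes(\std^\vee)^{\otimes a'}$. If $a\neq a'$, the two sheaves live on different components of $\Bun_n$. If $a=a'$, the center of $\GL_n$ acts trivially on $V$. Each component of $\cP_n^{\mathrm{irr}}$ is a gerbe under this center over an affine variety. Hence the vector bundle attached to $V$ is a direct summand of a trivial bundle on each component. So $t_Vj_!\sigma'$ is a direct summand of a sum of copies of $j_!\sigma'$. Finally, $\langle j_!\sigma,j_!\sigma'\rangle$ is a complex of $\Lambda$-vector spaces.
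\end{proof}

\section{General case}\label{sec-general}
\subsection{}
In this section we prove the main theorems. Put $\cT_0=\DT$. For $n\ge1$, define $\cT_n\subset D(\Bun_n)$ inductively as the localizing subcategory generated by $\cS_n$ and by $\Eis(\cT_{n_1}\boxtimes\cT_{n_2})$ for $n=n_1+n_2$ with $n_1,n_2>0$. It is stable under Tate twists. Up to isomorphism, a given bundle has only finitely many modifications of length one, and two given bundles have only finitely many extensions. Hence $\cT_n$ is generated by objects supported on finitely many strata.

\subsection{}\label{nonbasic}
Let $b$ be non-basic. Write its bundle as $E_{b_1}\oplus E_{b_2}$, where both summands are non-zero and all slopes of $E_{b_1}$ exceed those of $E_{b_2}$. Then $J_b=J_{b_1}\times J_{b_2}$. Let $i$ be the inclusion of $\Bun_{n_1}^{b_1}\times\Bun_{n_2}^{b_2}$. The Harder--Narasimhan filtration identifies the inverse image of this stratum under $\beta$ with $\Bun_n^b$. Under the identifications of \ref{strata}, Lemma \ref{acyclic} gives
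\begin{equation}\label{HN}
 \Eis(i_!M)\cong i_{b!}M,\qquad i^*\CT\cF\cong i_b^*\cF\otimes\theta(m)[a]
\end{equation}
for some character $\theta$ and integers $m$, $a$ depending only on $b_1$, $b_2$. By induction, for every $b$ there is a character $\theta_b$ such that, up to a fixed twist and shift,
\begin{equation}\label{stalk}
 \langle i_{b!}M,\cF\rangle\cong(M\otimes i_b^*\cF\otimes\theta_b)_{J_b}.
\end{equation}
In particular, taking $M=\theta_b^{-1}\otimes\ind_U^{J_b}\Lambda$ recovers the invariants $(i_b^*\cF)^U$.

\subsection{Proposition}\label{stable}
\textit{For every $n$ the following hold.
\begin{itemize}
 \item[\textup{(i)}] $T^\pm_\lambda\cT_n\subset\cT_n\boxtimes\cL$ for every $\lambda$.
 \item[\textup{(ii)}] $\cT_n\otimes\eta_n\subset\cT_n$ for every $\eta$.
 \item[\textup{(iii)}] $\CT_{n_1,n_2}\cT_n\subset\cT_{n_1}\boxtimes\cT_{n_2}$.
 \item[\textup{(iv)}] $i_{b!}(\theta\otimes i_b^*\cF)\in\cT_n$ for $\cF\in\cT_n$, every $b$ and every character $\theta$ of $J_b$.
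 \item[\textup{(v)}] $\langle\cT_n,\cT_n\rangle\subset\DT$.
\end{itemize}}

\begin{proof}
Suppose that the assertions are known in smaller ranks.

(i) By Lemma \ref{pieri} it suffices to treat $T_r^\pm$. On $\cS_n$ we use Proposition \ref{sc} (i), and on Eisenstein series we use Lemma \ref{commute}.

(ii) On $\cS_n$ this is Proposition \ref{sc} (ii). We have $\alpha^*\eta_n\cong\beta^*(\eta_{n_1}\boxtimes_R\eta_{n_2})$. By the bar resolution, the product over $R$ is a colimit of sums of copies of the product over $\Lambda$. The projection formula then gives the assertion for Eisenstein series.

(iii) Combine Proposition \ref{sc} (iii) and Proposition \ref{CTEis}.

(iv) For non-basic $b$ this follows from \eqref{HN}, from (iii), and from (iv) in smaller ranks. Let $b$ be basic. We may assume that $\cF$ is supported on finitely many strata in the component containing $b$. All of them other than $b$ are non-basic, so excision gives $i_{b!}i_b^*\cF\in\cT_n$. Every character of $J_b$ factors through the reduced norm, and we conclude by (ii).

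(v) If one of the two objects is an Eisenstein series, use $\langle\Eis\cF,\cF'\rangle\cong\langle\cF,\CT\cF'\rangle$, (iii), and (v) in smaller ranks. Otherwise use Proposition \ref{sc} (iv).
\end{proof}

\subsection{Proposition}\label{blocks}
\textit{For every $b$ and every Bernstein block $\s$ of $J_b$ there is an invertible $\chi_{b,\s}\in\DM$ with the following property. For $M\in D(J_b)\otimes\DM$ in the block $\s$, we have $i_{b!}M\in\cT_n$ if and only if $M\otimes\chi_{b,\s}^{-1}\in D(J_b)\otimes\DT$.}

\begin{proof}
Say that $(b,\s)$ is \textsl{reached} if there is an invertible $\chi$ with $i_{b!}\pi\otimes\chi\in\cT_n$ for all $\pi$ in $\s$. It is enough to check this for one projective generator of $\s$. We show by induction on $n$ that every pair is reached.

\smallskip
\textit{Step 1.} If $b$ is non-basic, then $\s$ is a product of blocks of $J_{b_1}$ and $J_{b_2}$, and we use \eqref{HN}. Suppose that $b$ is basic and $\s$ is not supercuspidal. Bernstein's projective generator of $\s$ (\cite[VI.10.1]{Re}) is parabolically induced from a representation $\pi_1\boxtimes\pi_2$ of a maximal Levi subgroup $J_{b_1}\times J_{b_2}$, with each $\pi_i$ in a single block. Here $b_1$, $b_2$ are basic of the same slope as $b$. Over these strata $\Bun_{n_1,n_2}$ is the classifying stack of the parabolic subgroup. So $\Eis$ is parabolic induction there, and $(b,\s)$ is reached. If $b$ is trivial and $\s$ is supercuspidal, we may take $\chi=\Lambda$. In particular, all pairs with $b$ of degree $0$ are reached.

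\smallskip
\textit{Step 2.} We claim that $\langle\cF,\cT_n\rangle=0$ implies $\cF=0$, for any $\cF\in D(\Bun_n)$. We may assume that $\cF$ lives on the component of degree $d$. If $d=0$, all its stalks vanish by Step 1 and \eqref{stalk}. In general, Proposition \ref{stable} (i) gives $t^\pm\cT_n\subset\cT_n$. By \eqref{adj}, the assumption on $\cF$ passes to $t^\pm\cF$. Thus $(t^\pm)^{|d|}\cF=0$ for the sign which leads to degree $0$. Since $t^\pm$ kills no non-zero object, $\cF=0$.

\smallskip
\textit{Step 3.} Let $b$ be basic and $\s$ supercuspidal. Put $H=J_b$, and let $H^0$ be the kernel of the valuation of the reduced norm. Let $\rho$ be an irreducible constituent of the restriction to $H^0$ of an irreducible representation in $\s$. Its matrix coefficients have compact support, so the $\rho$-isotypic representations form a direct factor of the category of representations of $H^0$. Moreover $P=\ind_{H^0}^H\rho$ is a projective generator of $\s$ (\cite[Chapters IV and VI]{Re}). Put $P'=\ind_{H^0}^H\rho^\vee$.

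Let $\cF\in\cT_n$. Apply Proposition \ref{stable} (iv), and then (ii) to the universal unramified character with values in $\Lambda[\Z]$. We find that $i_{b!}\ind_{H^0}^H(i_b^*\cF|_{H^0})$ lies in $\cT_n$. Passing to the $\rho$-isotypic and the $\rho^\vee$-isotypic summands, we obtain
\begin{equation}\label{two}
 i_{b!}P\otimes\langle i_{b!}P',\cF\rangle\in\cT_n,\qquad
 i_{b!}P'\otimes\langle i_{b!}P,\cF\rangle\in\cT_n.
\end{equation}
By Step 2 there is $\cF\in\cT_n$ such that $M=\langle i_{b!}P',\cF\rangle\neq0$. By Step 2 applied to $i_{b!}P\otimes M$, there is $\cF'\in\cT_n$ such that $M\otimes M'\neq0$, where $M'=\langle i_{b!}P,\cF'\rangle$. Now \eqref{two} and Proposition \ref{stable} (v) show that
\[
 \langle i_{b!}P\otimes M,\,i_{b!}P'\otimes M'\rangle\cong(P\otimes P')_H\otimes M\otimes M'
\]
is Tate. The first factor is a non-zero vector space. Hence $M\otimes M'$ is non-zero and Tate. By Lemma \ref{summand}, $M$ has an invertible direct summand $\chi$. Then $i_{b!}P\otimes\chi\in\cT_n$, and $(b,\s)$ is reached.

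\smallskip
\textit{Step 4.} Let $\chi_{b,\s}$ be the motive just found. The ``if'' part is clear. Conversely, assume that $i_{b!}M\in\cT_n$. Let $\chi'$ be the motive attached to the block $\theta_b^{-1}\otimes\s^\vee$, and let $\pi'$ be the component of $\theta_b^{-1}\otimes\ind_U^{J_b}\Lambda$ in this block. Pair $i_{b!}M$ with $i_{b!}\pi'\otimes\chi'$. By \eqref{stalk} and Proposition \ref{stable} (v), $M^U\otimes\chi'$ is Tate for every compact open subgroup $U$. The case $M=\pi\otimes\chi_{b,\s}$ shows that $\chi_{b,\s}\otimes\chi'$ is Tate. Therefore $M^U\otimes\chi_{b,\s}^{-1}$ is Tate for every $U$, as required.
\end{proof}

\subsection{Theorem}\label{MainB}
\textit{Let $V$ be an algebraic representation of $\GL_n$, and $\s$, $\s'$ Bernstein blocks of $J_b$, $J_{b'}$. For every $\pi$ in $\s$ we have
\[
 (i_{b'}^*T_Vi_{b!}\pi)_{\s'}\otimes\chi_{b,\s}\otimes\chi_{b',\s'}^{-1}\in D(J_{b'})\otimes\cL.
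\]
The same holds, with $\cL^{\boxtimes h}$ in place of $\cL$, for a composite of $h$ Hecke operators at independent points of $\Div^1$.}

\begin{proof}
We may assume that $V$ is irreducible. Up to an invertible object of $\cL$, the functor $T_V$ is then a direct summand of a composite of operators $T_1^\pm$. By Proposition \ref{stable} (i) it sends $\cT_n$ to $\cT_n\boxtimes\cL$, and a composite of $h$ such operators sends $\cT_n$ to $\cT_n\boxtimes\cL^{\boxtimes h}$. By Proposition \ref{blocks}, $i_{b!}\pi\otimes\chi_{b,\s}$ lies in $\cT_n$. By Propositions \ref{stable} (iv) and \ref{blocks}, the functor $\cF\longmapsto(i_{b'}^*\cF)_{\s'}\otimes\chi_{b',\s'}^{-1}$ sends $\cT_n$ to $D(J_{b'})\otimes\DT$. The theorem follows.
\end{proof}

\subsection{Theorem}\label{MainA}
\textit{Let $(G,b,\mu)$ be a local Shimura datum over $K$ with $G=\prod_a\Res_{K_a/K}G_a$, where each $G_a$ is an inner form of $\GL_{n_a}$ over a finite extension $K_a$. For every $i$ there is a smooth representation $H^i$ of $G(K)\times J_b$ over $\overline{\Q}$, with a commuting Weil--Deligne structure for $K_\mu$, such that $H^i_\ell\cong H^i\otimes_{\overline{\Q},\iota}\Ql$ as representations of $G(K)\times J_b\times W_{K_\mu}$ for all $\ell\neq p$ and all $\iota$.}

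\begin{proof}
Let $T_\mu$ be the functor defined by the Hecke correspondence of type $\mu$ on $\Bun_G$. For a representation $\pi$ of $G(K)$ put $M(\pi)=i_b^*T_\mu j_!\pi$. It is a representation of $J_b$ in $D(\Div^1_{K_\mu})$. The space $\M_U$ classifies modifications of type $\mu$ between the trivial $G$-bundle, with level structure $U$, and the bundle attached to $b$ (\cite[Lectures 23--24]{SW}, \cite[IX.3]{FS}). By base change, $M(\ind_U^{G(K)}\Lambda)$ is the $!$-pushforward of $\Lambda$ from $\M_U$, with its action of $J_b$ and its Weil descent datum. By Lemma \ref{comparison}, its realization has cohomology $H^i_c(\M_{U,C},\Ql)$.

There is an isomorphism $\Bun_G\cong\prod_a\Bun_{n_a}$, the $a$th factor being formed over $K_a$, which sends the trivial $G$-bundle to a product of basic strata (\cite[III.4, IX.6]{FS}). Over $\Spd C$, the correspondence of type $\mu$ becomes a composite of minuscule Hecke correspondences on the factors, one at each of the distinct points of $\Div^1_{K_a}$ given by the $K$-embeddings $K_a\longrightarrow C$. Let $\s$ and $\s'$ be blocks of $G(K)$ and $J_b$. They are products of blocks of the factors. By Theorem \ref{MainB} there is an invertible $\chi=\chi(\s,\s')\in\DM$ such that
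\[
 L_{\s,\s'}(\pi)=M(\pi_\s)_{\s'}\otimes\chi^{-1}
\]
is mixed Tate over $\Spd C$ for every $\pi$. By \ref{div} it is mixed Tate over $\Div^1_{K_\mu}$.

After we forget the Tate twists, $L_{\s,\s'}(\pi)$ is a complex of $\Lambda$-vector spaces with an action of $J_b$ and a Weil--Deligne structure, functorial in $\pi$. Define
\[
 H^i=\bigoplus_{\s,\s'}\ \varinjlim_U H^{\,i-d(\chi(\s,\s'))}\bigl(L_{\s,\s'}(\ind_U^{G(K)}\Lambda)\bigr).
\]
Functoriality in $\pi$ makes it a smooth representation of $G(K)$. By Lemma \ref{degree}, its definition involves no prime $\ell$. The realization of $\chi(\s,\s')$ is a line in degree $d(\chi(\s,\s'))$ on which all three groups act trivially. The description of the realization of mixed Tate motives in \ref{real} now gives $H^i\otimes_{\Lambda,\iota}\Ql\cong H^i_\ell$.
\end{proof}

\subsection{}
The proof does not identify the motives $\chi_{b,\s}$. For other reductive groups one would need an analogue of Proposition \ref{CTEis}, and a substitute for the fact that supercuspidal representations of $\GL_n(K)$ have irreducible parameters. We prove nothing here about arbitrary quasi-compact rigid spaces. For those, independence of $\ell$ in each degree contains the same question for smooth affine varieties over finite fields, which remains open.

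\end{document}
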